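# Minimaxity under Strong Stochastic Transitivity: the Exact Rate and a Low-Degree Barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider estimation of the matrix of pairwise winning probabilities among $n$ items under strong stochastic transitivity. With one comparison per pair, the minimax risk in normalized squared Frobenius norm was known to lie between orders $1/n$ and $(\log n)^2/n$. We prove that it is of order $1/n$. If each pair is observed with probability $p$, it is of order $1\wedge(np)^{-1}$.

The estimator descends a hierarchy of packings by pairwise tests, so its risk is governed by local metric entropy. We determine this entropy, up to constants, for bivariate isotonic matrices with unknown row and column orders. Along the way we prove the conjecture of Gao and Wellner that the entropy of multivariate monotone functions has no logarithmic factor at the critical exponent.

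We also show that polynomial estimators of degree at most $n^{c_0}$, for an absolute constant $c_0>0$, have worst-case risk at least of order $n^{-1+1/276}$. Within the low-degree model of computation, the problem therefore has a polynomial statistical–computational gap.

## 1 Introduction

### 1.1 Problem Formulation

Let $M_{ij}$ be the probability that item $i$ beats item $j$, for $i,j\in[n]$ and $n\ge2$. Call a collection of vectors a *chain* if any two of them are comparable coordinatewise. The class of *strongly stochastically transitive* (SST) matrices is

$$
\mathcal S_n:=\{M\in[0,1]^{n\times n}:\ M_{ij}+M_{ji}=1\text{ for all }i,j,\text{ and the rows of }M\text{ form a chain}\}.
$$

Thus the items have an unknown ranking, and a better item does at least as well against every opponent. The class contains the Bradley–Terry, Thurstone and noisy sorting models.

For $i<j$, let $O_{ij}\sim\operatorname{Ber}(p)$ and $Y_{ij}\sim\operatorname{Ber}(M_{ij})$, all independent, where $p\in(0,1]$ is known. We observe $O_{ij}$ and $O_{ij}Y_{ij}$. Writing $\|M\|^2$ for the average of the squared entries of $M$, the minimax risk is

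$$
\mathcal R_{n,p}:=\inf_{\hat M}\sup_{M\in\mathcal S_n}\mathbb E\|\hat M-M\|^2 .
$$

Two questions go back to Shah, Balakrishnan, Guntuboyina and Wainwright [23]. What is the exact order of $\mathcal R_{n,p}$? Can an efficient estimator attain it? We answer the first completely, and the second for low-degree polynomial estimators.

### 1.2 Related Literature

**Local entropy and estimation by testing.** Building estimators from pairwise tests is an idea of Le Cam [16] and Birgé [1]. Neykov [21] organized the tests along successively finer local packings. Li and Neykov [17] combine such a tree with robust comparisons of squared losses, and show that local entropy determines the risk of regression over star-shaped classes. Their scheme is our starting point.

**Permutation-based models.** Chatterjee [4] studied estimation of SST matrices, and [23] proved

$$
1/n\lesssim\mathcal R_{n,1}\lesssim(\log n)^2/n .
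$$

The bounds of Mao, Pananjady and Wainwright [19] for rectangular matrices also have logarithmic gaps. Mao, Weed and Rigollet [20] removed the logarithms for noisy sorting by bounding the entropy of Kendall tau balls. That is the closest antecedent of Lemma 2.3. The use of sorting as a contraction appears in [12].

**Monotone functions.** Gao and Wellner [13] found the $L_q$ entropy of bounded monotone functions on $[0,1]^d$, except at $q=d/(d-1)$. There their upper bound has a logarithmic factor, which they conjectured to be unnecessary. They removed it for covering numbers when $d\ge3$, leaving bracketing numbers and the case $d=q=2$ open. The risk bounds for bivariate isotonic regression in [5, 8, 15] also contain logarithms. Our proof uses adaptive dyadic partitions [2] and tree coding [6]. Its counting lemma is related to the weak-type estimate of [7].

**Computation.** Under closely related sampling schemes, and up to subpolynomial factors, polynomial-time rates have improved from $n^{-1/2}$ [23] to $n^{-3/4}$ [19] and $n^{-5/6}$ [18, 22]. Level-set estimation has no polynomial computational gap [14]. The planted clique barrier of [24] concerns adaptation to simple matrices and does not exclude the worst-case rate $1/n$. We know of no earlier computational lower bound that excludes that rate.

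We use the low-degree estimation framework of Schramm and Wein [25], with conditioning on latent variables as in Even, Giraud and Verzelen [11]. Hiding a signal by matching moments is familiar from [9].

### 1.3 Our Contributions

- **Sharp entropy.** We prove the Gao–Wellner conjecture in every dimension, including its bracketing version. We then determine the local entropy of permuted bivariate isotonic matrices at every scale.
- **The exact minimax rate.** For all $n\ge2$ and $p\in(0,1]$,
$$
\mathcal R_{n,p}\asymp1\wedge\frac1{np}.
$$
We also obtain exact rates for bivariate isotonic regression and for rectangular permuted matrices, allowing finite-variance noise and adversarial contamination.
- **A polynomial gap for low-degree estimators.** Such estimators have worst-case risk $\gtrsim n^{-1+1/276}$. The theorem is unconditional. For general polynomial-time algorithms it is evidence of hardness, not a proof.

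### 1.4 Organization

Section 2 contains the entropy bounds, and Section 3 derives the minimax rate. Section 4 treats low-degree estimators. Section 5 gives two further applications, and Section 6 concludes. Appendices A, B and C prove the results of Sections 2, 3 and 4.

### 1.5 Notation and Definitions

Constants in $\lesssim$, $\gtrsim$ and $\asymp$ are absolute unless a subscript indicates otherwise. The constant $C$ may change between lines. The closed ball for $\|\cdot\|$ is $B_2(M,\eta)$.

**Definition 1.1 (Local packing number).** A $\delta$-packing is a set whose distinct points are at distance at least $\delta$. We write $\mathcal M^{\rm loc}_{\mathcal F}(\eta,c)$ for the largest size of an $(\eta/c)$-packing of $B_2(M,\eta)\cap\mathcal F$, over $M\in\mathcal F$.

**Definition 1.2 (Monotone classes).** Let $\mathcal F_d$ be the class of coordinatewise nondecreasing functions $[0,1]^d\to[0,1]$. For $n_1\ge n_2$, let $\mathcal I$ consist of the matrices in $[0,1]^{n_1\times n_2}$ that are nondecreasing in both indices. Put $A(\pi,\sigma)_{ij}:=A_{\pi(i),\sigma(j)}$ and

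$$
\mathcal P:=\{A(\pi,\sigma):A\in\mathcal I,\ \pi,\sigma\text{ permutations}\}.
$$

A matrix with entries in $[0,1]$ belongs to $\mathcal P$ exactly when its rows form a chain and its columns form a chain. In particular, $\mathcal S_n\subset\mathcal P$ when $n_1=n_2=n$.

## 2 Entropy Bounds

Fix $d\ge2$ and $f\in\mathcal F_d$. For a dyadic cube $Q=x_Q+[0,2^{-j})^d\subset[0,1)^d$ of level $j$, put

$$
\omega(Q):=f(x_Q+2^{-j}\mathbf 1)-f(x_Q).
$$

Call $Q$ *$\tau$-heavy* if $\omega(Q)>\tau2^{j(d-1)}$. Counting heavy cubes one level at a time loses a factor $\log(1/\tau)$. The next lemma counts all levels together.

**Lemma 2.1.** For every $\tau>0$, there are at most $2\cdot5^d/\tau$ cubes that are $\tau$-heavy.

**Theorem 2.2 (Entropy at the critical exponent).** Let $d\ge2$, $q=d/(d-1)$ and $0<\delta\le1$. The number of $L_q$ brackets of width $\delta$ needed to cover $\mathcal F_d$ satisfies

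$$
\log N_{[\,]}(\delta,\mathcal F_d,L_q)\lesssim_d\delta^{-d}.
$$

For small $\delta$, this matches the lower bound of order $\delta^{-d}$ for covering numbers in [13].

Unknown permutations can contribute order $n\log n$ to the global entropy. Locally they contribute much less.

**Lemma 2.3.** Let $A\in\mathcal I$ and $r,\delta>0$. The set

$$
\{A(\pi,\mathrm{id}):\|A(\pi,\mathrm{id})-A\|\le r\}
$$

is a union of at most $\{2e(2+r^2/\delta^2)\}^{n_1}$ sets of diameter at most $\delta$. The analogous statement holds for columns, with exponent $n_2$.

**Theorem 2.4 (Local entropy).** Fix $c\ge20$. For $0<\eta\le1$,

$$
\log\mathcal M^{\rm loc}_{\mathcal P}(\eta,c)\asymp_c n_1+\min\{\eta^{-2},\ n_2/\eta,\ n_1n_2\}.
$$

The upper bound holds for every $\eta>0$.

## 3 Minimax Rate under Strong Stochastic Transitivity

### 3.1 Lower Bound

The following bound is essentially that of [23]. We include a proof covering all $p$.

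**Lemma 3.1.** $\mathcal R_{n,p}\gtrsim1\wedge(np)^{-1}$.

### 3.2 Upper Bound

For $F,G\in\mathcal S_n$, say that $G$ *beats* $F$ if

$$
Z_{F,G}:=\sum_{i<j}O_{ij}\big\{(Y_{ij}-F_{ij})^2-(Y_{ij}-G_{ij})^2\big\}>0 .
$$

Two matrices cannot beat each other. The outcomes are bounded, so the trimming used in [17] is not needed here.

**Lemma 3.2.** If $\|G-M\|\le\delta$ and $\|F-G\|\ge3\delta$, then $G$ fails to beat $F$ with probability at most $\exp(-pn^2\delta^2/18)$.

Put $r_j=2^{-j}$, and fix a maximal $(r_j/4)$-packing $\mathcal L_j$ of $\mathcal S_n$ for each $j\ge0$. The *offspring* of $F\in\mathcal L_{j-1}$ are the points of $\mathcal L_j\cap B_2(F,3r_j)$. This set is nonempty by maximality.

**Algorithm 1 (Descent through the packings).**

1. Let $J\ge0$ be the largest integer with $r_J^2\ge C_1/(np)$, where $C_1$ is a large absolute constant. Set $J=0$ if there is none. Choose any $F_0\in\mathcal L_0$.
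2. For $j=1,\dots,J$, let $F_j$ be an offspring of $F_{j-1}$ that is not beaten by any offspring at distance at least $3r_j/4$ from it. If none qualifies, take any offspring.
3. Return $F_J$.

All choices follow a fixed ordering of the packings.

**Theorem 3.3.** Algorithm 1 satisfies $\sup_{M\in\mathcal S_n}\mathbb E\|F_J-M\|^2\lesssim1\wedge(np)^{-1}$. Consequently,

$$
\mathcal R_{n,p}\asymp1\wedge\frac1{np}.
$$

## 4 Lower Bound for Low-Degree Estimators

We now allow $R$ independent comparisons of every pair. An estimator has *degree at most $D$* if each of its entries is a real polynomial of degree at most $D$ in the outcomes. Its coefficients may depend on independent randomness. Since that randomness can select the pairs to be used, the model includes partial observation.

**Theorem 4.1.** Let $c_0=10^{-5}$. For all sufficiently large $n$ and all $R,D\le n^{c_0}$, every estimator of degree at most $D$ satisfies

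$$
\sup_{M\in\mathcal S_n}\mathbb E\|\hat M-M\|^2\gtrsim n^{-1+1/276}.
$$

Informally, the hard matrices are staircases of blocks. In a hidden set of blocks, we raise a small top corner and lower a small bottom corner. The opposite signs cancel the cumulants of odd order. Covariances within rows and columns would still reveal the hidden blocks, so we cancel their dependence on the hidden set with small monotone row and column effects.

**Parameters.** Let $z=\lfloor(n/2)^{1/552}\rfloor$ and set

$$
K=z^{24},\quad k=z^{528},\quad m=Kk,\quad \rho=z^{-12},\quad x=z^{-245},\quad h=\frac1{32K}.
$$

**Types.** A type $t$ takes values in $\{\pm1,\dots,\pm(6K+1)\}$. The top type $6K+1$ and the bottom type $-(6K+1)$ each have probability $x$. The other types are equally likely. Let $\chi(t)$ be $1$ at the top type, $-1$ at the bottom type and $0$ elsewhere. Let $w(t,t')$ be $1$ if both types are top, $-1$ if both are bottom and $0$ otherwise.

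**Row and column effects.** For $l\in[2K]$, let $g_l$ be the odd function taking the values

$$
\sqrt{K/(1-2x)}\,(1,-2,1)\quad\text{at}\quad(3l-2,\,3l-1,\,3l)
$$

and vanishing at the other positive types. Put

$$
\bar g=\frac1K\sum_{l=1}^Kg_l,\qquad
\gamma=\frac{\mathbb E[t\chi(t)]}{\mathbb Et^2},\qquad
\varsigma^2=x^2\,\mathbb E(\chi(t)-\gamma t)^2,\qquad
\lambda=12Kx^{3/2}.
$$

For $b\in[K]$, define

$$
\varphi_b^0(t)=\lambda t+\varsigma\sqrt K\,g_{K+b}(t),\qquad
\varphi_b^1(t)=(\lambda-x\gamma)t+\varsigma\sqrt K\,(g_b-\bar g)(t).
$$

**The prior.** Split the rows of an $m\times m$ matrix into $K$ groups of size $k$, and likewise the columns. Independently draw row types $t_i$, column types $t'_j$, and variables $S_{ab}\sim\operatorname{Ber}(\rho)$ for $a,b\in[K]$. For row $i$ in group $a$ and column $j$ in group $b$, set

$$
\Delta_{ij}=S_{ab}\,w(t_i,t'_j)+\varphi_b^{S_{ab}}(t_i)+\varphi_a^{S_{ab}}(t'_j),
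\qquad
A_{ij}=\frac12+\frac{a+b}{8K}+h\Delta_{ij}.
$$

On the first $2m$ items, let

$$
M=\begin{pmatrix}\tfrac12\mathbf 1\mathbf 1^\top&A\\ \mathbf 1\mathbf 1^\top-A^\top&\tfrac12\mathbf 1\mathbf 1^\top\end{pmatrix}.
$$

The remaining items always lose to these, and beat one another with probability $1/2$.

**Lemma 4.2.** For sufficiently large $n$, the following hold.

1. Each $\varphi_b^s$ is odd and nondecreasing, and $\|\varphi_b^s\|_\infty\le CK^2x^{3/2}\le1/4$.
2. Almost surely, $A\in[1/2,7/8]^{m\times m}$ and $M\in\mathcal S_n$.
3. Given $S$, the arrays $\Delta$ and $-\Delta$ have the same law.
4. For distinct entries $e,e'$, the covariance $\operatorname{Cov}(\Delta_e,\Delta_{e'}\mid S)$ does not depend on $S$.
5. $\sum_e\operatorname{Var}(A_e)\ge z^{554}/1024$.

Write $\kappa$ for the joint cumulant, and define

$$
\Sigma_L:=\sum_{e_1,\dots,e_L\in[m]^2}\kappa(A_{e_1},\dots,A_{e_L})^2 .
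$$

The next lemma is a version of the Schramm–Wein bound [25].

**Lemma 4.3.** Under this prior, every estimator of degree at most $D$ satisfies

$$
n^2\,\mathbb E\|\hat M-M\|^2\ge\sum_e\operatorname{Var}(A_e)-\sum_{L=2}^{D+1}(16R)^{L-1}\Sigma_L .
$$

**Lemma 4.4.** For every $L\ge2$, we have $\Sigma_L\le z^{283}\,(CL^{10}z^{-1/2})^L$.

## 5 Examples

We use the following case of the heavy-tailed minimax theorem in [17, Section 3]. Let $\mathcal F$ be a star-shaped class of $[0,1]$-valued functions with $L_2(\mathbb P_X)$-diameter $1$. Draw $N$ independent pairs with $Y=f^*(X)+\xi$, where $f^*\in\mathcal F$, $\mathbb E[\xi\mid X]=0$ and $\mathbb E[\xi^2\mid X]\le1$. An adversary then replaces at most $\lfloor\epsilon N\rfloor$ pairs, with $\epsilon\le1/64$. The minimax squared $L_2(\mathbb P_X)$ risk, over all such noise laws and adversaries, is of order

$$
\big((\eta^*)^2\vee\epsilon\big)\wedge1,\qquad
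\eta^*:=\sup\{\eta>0:N\eta^2\le\log\mathcal M^{\rm loc}_{\mathcal F}(\eta,c)\},
\tag{1}
$$

where $c$ is a sufficiently large absolute constant. The results of Sections 2–4 do not depend on (1).

### 5.1 Bivariate isotonic regression

Let $X$ be uniform on $[0,1]^2$ and let $\mathcal F=\mathcal F_2$. Theorem 2.2 bounds the local entropy by $C\eta^{-2}$. The block construction in Appendix A.4 gives the reverse bound for $\eta\le1$. By (1), the minimax risk is of order

$$
N^{-1/2}\vee\epsilon .
$$

In particular, the uncontaminated rate has no logarithmic factor.

### 5.2 Permuted matrices with corrupted observations

In crowdsourcing, the rows of a matrix in $\mathcal P$ represent workers of unknown ability, and the columns represent tasks of unknown difficulty. Let $X$ be a uniformly chosen entry. The class $\mathcal P$ is star-shaped about zero and has diameter $1$. Theorem 2.4 and (1) give the minimax rate

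$$
\left[\frac{n_1}{N}+\min\left\{\frac1{\sqrt N},\ \Big(\frac{n_2}{N}\Big)^{2/3},\ \frac{n_1n_2}{N}\right\}+\epsilon\right]\wedge1
$$

for all $n_1\ge n_2$ and all $N$. At $\epsilon=0$, this is the rate identified up to logarithms in [19].

## 6 Discussion

### 6.1 Summary

At accuracy $n^{-1/2}$, an SST matrix has local entropy of order $n$. Neither its monotone shape nor its unknown ranking adds a logarithm, and descent by pairwise tests attains risk of order $1/n$. Low-degree estimators lose a polynomial factor.

### 6.2 Future Research Directions

We have not optimized the exponent $1/276$. The best known polynomial-time estimators lose a factor of about $n^{1/6}$, so the size of the computational gap remains undetermined. It would also be valuable to derive a gap for all polynomial-time algorithms from a standard assumption such as planted clique. Finally, our upper bound does not decide whether least squares attains the exact minimax rate.

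## Appendix A. Proofs for Section 2

### A.1 Proof of Lemma 2.1

Put $a_j=\tau2^{j(d-1)}$, and let $j(Q)$ be the level of $Q$. Heavy cubes have $a_{j(Q)}<1$, so there are finitely many. Extend $f$ monotonically to $\mathbb R^d$ by clipping each coordinate to $[0,1]$.

Fix $y\in\mathbf 1^\perp$. The function $g(s)=f(y+s\mathbf 1)$ is nondecreasing, with total increase at most $1$. For each heavy cube $Q$ met by this line, choose $s_Q$ with $y+s_Q\mathbf 1\in Q$, and set

$$
I_Q=[s_Q-2^{-j(Q)},\ s_Q+2^{-j(Q)}].
$$

The left endpoint corresponds to a point below the lower corner of $Q$, and the right endpoint to a point above its upper corner. Hence $g$ increases by more than $a_{j(Q)}$ across $I_Q$.

Process these intervals from shortest to longest, keeping an interval if it is disjoint from those already kept. The kept cubes satisfy $\sum a_{j(Q)}\le1$. Charge each cube $Q$ to a kept cube $Q^*$ with $j(Q^*)\ge j(Q)$ and $I_Q\cap I_{Q^*}\ne\varnothing$.

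A cube of level $j$ charged to $Q^*$ contains a point within sup-distance $2\cdot2^{-j}$ of $y+s_{Q^*}\mathbf 1$. There are at most $5^d$ such cubes. Since $\sum_{j\le j(Q^*)}a_j\le2a_{j(Q^*)}$, we obtain

$$
\sum_{Q\text{ heavy and met by the line}}a_{j(Q)}\le2\cdot5^d .
$$

Let $V$ be the volume of the projection of $[0,1)^d$ onto $\mathbf 1^\perp$. A cube of level $j$ has projected volume $2^{-j(d-1)}V$. Integrating the last display over the projection of the unit cube gives

$$
\tau V\cdot\#\{\text{heavy cubes}\}\le2\cdot5^dV. \qquad\blacksquare
$$

### A.2 Proof of Theorem 2.2

Constants in this proof depend on $d$. Fix $\tau\in(0,1]$ and keep the notation $a_j$.

The parent of a heavy cube is heavy. Form the tree whose nodes are the unit cube and all children of heavy cubes. By Lemma 2.1, it has at most $C/\tau$ nodes. Its leaves are not heavy, and they partition $[0,1)^d$.

For a node $Q$ of level $j$, let $l_Q=\lfloor f(x_Q)/a_j\rfloor$. On a leaf,

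$$
a_jl_Q\le f\le a_j(l_Q+2).
$$

Together with the bounds $0$ and $1$ on the upper faces of the unit cube, these inequalities define a bracket containing $f$. Because $q(d-1)=d$, each leaf contributes $2^{-jd}(2a_j)^q=(2\tau)^q$ to the $q$th power of its width. The width is therefore at most $C\tau^{1-1/q}=C\tau^{1/d}$.

It remains to count the brackets. At the root, put $u_Q=l_Q\le1/\tau$. For a child $Q'$ of a heavy cube $Q$ of level $j$, put

$$
u_{Q'}=l_{Q'}-\lfloor l_Q/2^{d-1}\rfloor
=\left\lfloor\frac{f(x_{Q'})}{a_{j+1}}\right\rfloor-\left\lfloor\frac{f(x_Q)}{a_{j+1}}\right\rfloor .
$$

Then $0\le u_{Q'}\le1+\omega(Q)/a_j$.

Traverse the tree depth first. At each node, record whether it is heavy, and record $u_Q$ with a prefix code of length at most $1+2\log_2(1+u_Q)$ [10]. The resulting string determines the bracket. Applying Lemma 2.1 at each threshold $2^i\tau$ gives

$$
\sum_{Q\text{ heavy}}\log_2\frac{\omega(Q)}{a_{j(Q)}}
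\le\sum_{i\ge0}\#\{2^i\tau\text{-heavy cubes}\}\le\frac C\tau .
$$

The string thus has length at most $C/\tau$, so there are at most $e^{C/\tau}$ brackets. Take $\tau=(\delta/C)^d$. $\blacksquare$

### A.3 Proof of Lemma 2.3

Let $a_1\le\dots\le a_{n_1}$ be the rows of $A$, and let $|a|^2$ be the average of the squared coordinates of $a$. Increments along a chain are nonnegative vectors, so

$$
|a_{i''}-a_i|^2\ge|a_{i''}-a_{i'}|^2+|a_{i'}-a_i|^2\qquad(i\le i'\le i'').
\tag{2}
$$

Divide $[n_1]$ into consecutive cells as follows. The first cell starts at $1$. A new cell starts at the first row whose distance from the initial row of the current cell exceeds $\delta$. Let $b(i)$ be the index of the cell containing $i$.

By (2), two rows in the same cell are within distance $\delta$. Applying (2) along the initial rows of successive cells also gives

$$
|b(i)-b(i')|\le1+|a_i-a_{i'}|^2/\delta^2 .
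$$

If $\|A(\pi,\mathrm{id})-A\|\le r$, the integer vector $(b(\pi(i))-b(i))_{i\le n_1}$ therefore has $\ell_1$ norm at most $Tn_1$, where $T=1+r^2/\delta^2$. The number of such vectors is at most

$$
2^{n_1}\binom{\lfloor Tn_1\rfloor+n_1}{n_1}\le\{2e(T+1)\}^{n_1}.
$$

Two permutations with the same vector produce matrices whose corresponding rows are within distance $\delta$. The proof for columns is identical. $\blacksquare$

### A.4 Proof of Theorem 2.4

*Upper bound.* Row and column permutations are isometries of $\mathcal P$, so we may assume that the center $A_0$ belongs to $\mathcal I$. Let $M=A(\pi,\sigma)\in B_2(A_0,\eta)$ with $A\in\mathcal I$.

By the rearrangement inequality, sorting a vector cannot increase its distance from a sorted vector. Sorting within the rows of $M$, within its columns, or both, shows that

$$
\|A(\pi,\mathrm{id})-A_0\|\le\eta,\qquad
\|A(\mathrm{id},\sigma)-A_0\|\le\eta,\qquad
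\|A-A_0\|\le\eta .
\tag{3}
$$

Put $\delta=\eta/(5c)$, and let $\mathcal N$ be a maximal $\delta$-packing of $\mathcal I\cap B_2(A_0,\eta)$. We claim that

$$
\log|\mathcal N|\lesssim_c\min\{\eta^{-2},\,n_2/\eta,\,n_1n_2\}.
$$

This is trivial if $\delta>1$. Otherwise, the first bound follows from Theorem 2.2 with $d=2$, viewing matrices as step functions. For the second, cover each column separately, using the entropy bound $C/\delta$ for monotone functions from $[0,1]$ to $[0,1]$ [27, Theorem 2.7.5]. The third is the volume bound $|\mathcal N|\le(1+2\eta/\delta)^{n_1n_2}$.

Choose $A'\in\mathcal N$ with $\|A'-A\|\le\delta$. By (3), both $A'(\pi,\mathrm{id})$ and $A'(\mathrm{id},\sigma)$ are within $3\eta$ of $A'$. Apply Lemma 2.3 to $A'$ with $r=3\eta$. Label $M$ by $A'$ and by two of the resulting sets, one containing each of these matrices. There are at most $|\mathcal N|e^{C_cn_1}$ labels.

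If $M$ and $\tilde M=\tilde A(\tilde\pi,\tilde\sigma)$ have the same label, then

$$
\|M-\tilde M\|\le2\delta+\|A'(\pi,\sigma)-A'(\tilde\pi,\sigma)\|+\|A'(\tilde\pi,\sigma)-A'(\tilde\pi,\tilde\sigma)\|\le4\delta<\eta/c .
$$

An $(\eta/c)$-packing therefore contains at most one matrix with each label.

*Lower bound.* By the Varshamov–Gilbert bound [26, Lemma 2.9], the cube $\{0,1\}^s$ contains at least $2^{s/8}$ points at mutual Hamming distance at least $s/8$. For $s<8$, two antipodal points suffice.

First apply this to matrices whose rows are constant, with value $0$ or $\eta$. They lie in $\mathcal P\cap B_2(0,\eta)$ and yield an $(\eta/\sqrt8)$-packing with log-size $\gtrsim n_1$.

Next, for $l=1,2$, split $[n_l]$ into $K_l=n_l\wedge\lfloor1/\eta\rfloor$ intervals, each of length at least $n_l/(2K_l)$. For $\theta\in\{0,1\}^{K_1\times K_2}$, give block $(a,b)$ the value $\eta(a+b+\theta_{ab})/3$. These matrices belong to $\mathcal I$ and are within $\eta$ of the one with $\theta=0$. They yield a packing with separation $\eta/(3\sqrt{32})\ge\eta/20$ and log-size

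$$
\gtrsim K_1K_2\asymp\min\{\eta^{-2},\,n_2/\eta,\,n_1n_2\}. \qquad\blacksquare
$$

## Appendix B. Proofs for Section 3

### B.1 Proof of Lemma 3.1

Let $\alpha=\frac18(1\wedge(np)^{-1/2})$. For $\theta\in\{0,1\}^n$ supported on the first $\lfloor n/2\rfloor$ coordinates, put $M^\theta_{ij}=\frac12+\alpha(\theta_i-\theta_j)$. Then $M^\theta\in\mathcal S_n$, and

$$
\|M^\theta-M^{\theta'}\|^2\ge\alpha^2d_H(\theta,\theta')/n ,
$$

where $d_H$ is Hamming distance.

If $d_H(\theta,\theta')=1$, the Kullback–Leibler divergence between the observation laws is at most $5np\alpha^2\le5/64$. Their total variation distance is then at most $1/4$. Assouad's lemma [26, Theorem 2.12] gives $\max_\theta\mathbb E\,d_H(\hat\theta,\theta)\ge\frac38\lfloor n/2\rfloor$ for every $\hat\theta$.

Given $\hat M$, let $M^{\hat\theta}$ be its nearest point in this family. Since $\|M^{\hat\theta}-M^\theta\|\le2\|\hat M-M^\theta\|$, the worst-case risk of $\hat M$ is $\gtrsim\alpha^2$. $\blacksquare$

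### B.2 Proof of Lemma 3.2

Put $u=\|F-G\|$ and $s=pn^2u^2/6$. Then

$$
\mathbb EZ_{F,G}=\frac{pn^2}2\big(\|F-M\|^2-\|G-M\|^2\big)\ge\frac{pn^2}2(u^2-2u\delta)\ge s .
$$

The summands are independent and lie in $[-1,1]$. The summand indexed by $(i,j)$ has second moment at most $4p(F_{ij}-G_{ij})^2$, so the total variance is at most $12s$. Bernstein's inequality and $u\ge3\delta$ give

$$
\mathbb P(Z_{F,G}\le0)\le\exp\Big(-\frac{s^2}{24s+4s/3}\Big)\le e^{-s/26}\le e^{-pn^2\delta^2/18}. \qquad\blacksquare
$$

### B.3 Proof of Theorem 3.3

The loss is at most $1$, so we may assume $np\ge C_1$. Fix $M$, and choose $G_j\in\mathcal L_j$ with $\|G_j-M\|\le r_j/4$.

Let $\mathcal E_j$ be the event that $G_j$ beats every $F\in\mathcal L_j\cap B_2(M,5r_j)$ with $\|F-G_j\|\ge3r_j/4$. Theorem 2.4 with $c=20$ gives an absolute $C_0\ge1$ such that

$$
\log|\mathcal L_j\cap B_2(M,5r_j)|\le C_0(n+r_j^{-2}).
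$$

Take $C_1=1152C_0$. For $j\le J$ we have $r_j^{-2}\le n$, so the right side is at most $2C_0n\le pn^2r_j^2/576$. Lemma 3.2 with $\delta=r_j/4$ and a union bound yield

$$
\mathbb P(\mathcal E_j^c)\le\exp(-pn^2r_j^2/576)\le\exp(-4^{J-j}).
$$

Suppose that $\|F_{j-1}-M\|\le r_{j-1}$ and that $\mathcal E_j$ holds. Then $G_j$ is an offspring of $F_{j-1}$, and all offspring lie in $B_2(M,5r_j)$. Hence $G_j$ qualifies in Step 2, while no offspring at distance at least $3r_j/4$ from $G_j$ qualifies. It follows that $\|F_j-M\|\le r_j$.

Since $\|F_0-M\|\le r_0$, the final error is at most $r_J$ if all the events hold. If $\mathcal E_j$ is the first to fail, the final error is at most $r_{j-1}+\sum_{l\ge j}3r_l\le8r_j$. Therefore

$$
\mathbb E\|F_J-M\|^2\le r_J^2\Big(1+64\sum_{i\ge0}4^ie^{-4^i}\Big)\lesssim r_J^2<\frac{4C_1}{np}.
$$

Lemma 3.1 supplies the matching lower bound. $\blacksquare$

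## Appendix C. Proofs for Section 4

We use standard properties of joint cumulants. They are multilinear. A cumulant of order at least two is unchanged by adding constants, and vanishes if its arguments split into two nonempty independent families. In particular, it vanishes if one argument is constant. Also,

$$
\kappa(X_1,\dots,X_l)=\sum_{\Pi}(-1)^{|\Pi|-1}(|\Pi|-1)!\prod_{\beta\in\Pi}\mathbb E\prod_{i\in\beta}X_i ,
$$

where $\Pi$ ranges over the partitions of $[l]$. There are at most $l^l$ ordered partitions of $[l]$, so

$$
|\kappa(X_1,\dots,X_l)|\le l^l\max_\Pi\prod_{\beta\in\Pi}\Big|\mathbb E\prod_{i\in\beta}X_i\Big| .
\tag{4}
$$

### C.1 Proof of Lemma 4.2

The functions $g_l$ have disjoint supports and are orthonormal under the type distribution. Each is orthogonal to $t$ and to $\chi$, and $\|g_l\|_\infty\le3\sqrt K$. Moreover, $0\le\gamma\le\sqrt{2x}$ and $\varsigma^2\le2x^3$.

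*Part 1.* Oddness is immediate. The term of $\varphi_b^s$ involving the $g_l$ is bounded by $5Kx^{3/2}$. The linear term has slope between $10Kx^{3/2}$ and $12Kx^{3/2}$. This proves monotonicity and the sup-norm bound, which tends to zero as $z\to\infty$.

*Part 2.* We have $|\Delta_{ij}|\le2$, so $A_{ij}\in[1/2,7/8]$. Order the rows first by group and then by type. Within a group, $A$ is nondecreasing because $w$ and the $\varphi_b^s$ are. Between consecutive groups, the deterministic term increases by $4h$, which covers any decrease in $h\Delta$. The rows of $A$ thus form a chain, and so do its columns.

Since $A\ge1/2$, each of the first $m$ rows of $M$ dominates each of the next $m$. Those dominate the remaining rows, which are all equal. Hence $M\in\mathcal S_n$.

*Part 3.* Negating all types preserves their law and negates $\Delta$.

*Part 4.* Entries sharing neither a row nor a column are independent given $S$. Consider two distinct entries in row $i$ of group $a$, with columns in groups $b$ and $b'$. They are independent given $(S,t_i)$. Their conditional means are $\psi_b^{S_{ab}}(t_i)$ and $\psi_{b'}^{S_{ab'}}(t_i)$, where $\psi_b^s=sx\chi+\varphi_b^s$. Explicitly,

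$$
\psi_b^0=\lambda t+\varsigma\sqrt K\,g_{K+b},\qquad
\psi_b^1=\lambda t+x(\chi-\gamma t)+\varsigma\sqrt K\,(g_b-\bar g).
$$

The functions $t$, $\chi-\gamma t$ and $g_1,\dots,g_{2K}$ are mutually orthogonal, and

$$
\mathbb E(g_b-\bar g)(g_{b'}-\bar g)=\mathbf 1_{\{b=b'\}}-1/K .
$$

Consequently,

$$
\mathbb E\,\psi_b^s\psi_{b'}^{s'}=\lambda^2\mathbb Et^2+K\varsigma^2\mathbf 1_{\{b=b'\}}
$$

whenever $b\ne b'$, and also when $b=b'$ and $s=s'$. These are the only cases that occur, so the covariance does not depend on $S$. The argument for a shared column is the same.

*Part 5.* By Part 3, $\mathbb E\Delta_{ij}=0$. With probability $\rho x^2$, both types are top and $S_{ab}=1$, in which case $\Delta_{ij}\ge1$. Therefore

$$
\sum_e\operatorname{Var}(A_e)\ge m^2h^2\rho x^2=z^{554}/1024. \qquad\blacksquare
$$

### C.2 Proof of Lemma 4.3

Outcomes outside the block $A$ are independent of $A$ and of the outcomes inside it. We may therefore condition on them and on the estimator's randomness.

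Index the remaining outcomes by $u\in[m]^2\times[R]$, and write $A_u$ for the corresponding entry of $A$. Given $A$, generate the pairs $(Y_u,Z_u)$ independently as follows:

- With probability $1/8$, set $(Y_u,Z_u)=(1,8)$.
- With probability $1/8$, set $(Y_u,Z_u)=(0,-8)$.
- Otherwise, set $Z_u=0$ and draw $Y_u\sim\operatorname{Ber}\big(\tfrac43(A_u-\tfrac18)\big)$.

Then $Y_u\sim\operatorname{Ber}(A_u)$ given $A$. Conditionally on $A$, we have $\mathbb EZ_u=0$, $\mathbb EZ_uY_u=1$ and $\mathbb EZ_u^2=16$.

Fix an entry $e$ and let $X=A_e-\mathbb EA_e$. Using set exponents for products, define

$$
\kappa_\beta=\kappa\big(X,(A_u)_{u\in\beta}\big),\qquad U=\sum_{1\le|\beta|\le D}\kappa_\beta Z^\beta .
$$

For $|\alpha|\le D$, the moment–cumulant identity and $\kappa_\varnothing=0$ give

$$
\mathbb E[UY^\alpha]=\sum_{\beta\subseteq\alpha}\kappa_\beta\,\mathbb EA^{\alpha\setminus\beta}=\mathbb E[XA^\alpha]=\mathbb E[XY^\alpha].
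$$

Polynomials in binary variables may be taken multilinear. Hence every polynomial $f$ of degree at most $D$ satisfies

$$
\mathbb E(f-X)^2=\mathbb EX^2-2\mathbb E[Uf]+\mathbb Ef^2\ge\mathbb EX^2-\mathbb EU^2 .
$$

By orthogonality, $\mathbb EU^2=\sum_\beta16^{|\beta|}\kappa_\beta^2$. Now sum over $e$. Each tuple of $L$ entries accounts for at most $R^{L-1}$ pairs $(e,\beta)$, which proves the bound. $\blacksquare$

### C.3 Proof of Lemma 4.4

View a tuple $(e_1,\dots,e_L)$ as a bipartite multigraph whose vertices are rows and columns. Its *group graph* has the row and column groups it meets as vertices, and the blocks it meets as edges.

**Step 1: conditioning on $S$.** The law of total cumulance [3] states that

$$
\kappa(A_{e_1},\dots,A_{e_L})=h^L\sum_\Pi\kappa\big((c_\beta(S))_{\beta\in\Pi}\big),
\qquad c_\beta(S):=\kappa\big((\Delta_{e_i})_{i\in\beta}\mid S\big),
\tag{5}
$$

where $\Pi$ ranges over the partitions of $[L]$. Call the subgraph indexed by $\beta$ a *piece*.

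If a piece is disconnected, then $c_\beta=0$ by independence of the types. If its size is odd, then $c_\beta=0$ by Lemma 4.2(3). If it is a path of two edges, then $c_\beta$ is constant by Lemma 4.2(4), so its term in (5) vanishes unless it is the only piece.

We therefore retain only the following partitions:

- **(a)** Every piece is either connected with at least four edges, or consists of two copies of one edge.
- **(b)** $L=2$, and the only piece is a path of two edges.

**Step 2: bounding a term.** Write

$$
\Delta_e=S_ew_e+S_eu_e+u'_e .
$$

Here $S_e$ is the variable of the block containing $e$, the quantity $w_e$ is the corner function, and $u_e,u'_e$ are functions of the two types. By Lemma 4.2(1),

$$
|u_e|,\ |u'_e|\le\nu:=CK^2x^{3/2}.
$$

Expand each retained term of (5) by choosing one of the three summands for every edge. There are at most $(3L)^L$ combinations of a partition and such choices.

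Call an edge a *signal edge* if its first summand is chosen. For a piece with $l$ edges and $v$ vertices, let $l_1$ be its number of signal edges, let $l_0=l-l_1$, and let $v_1$ be the number of vertices touched by its signal edges. Let $T$ be the set of blocks whose variable $S_e$ appears in any chosen summand.

A product of factors $w_e$ vanishes unless every vertex involved has top or bottom type. By (4), the conditional cumulant of a piece is thus a monomial in $S$ times a number of absolute value at most $l^l\nu^{l_0}(2x)^{v_1}$. Applying (4) again, the joint cumulant of these monomials is at most $L^L\rho^{|T|}$ in absolute value. Each expanded term is therefore bounded by

$$
L^{2L}\rho^{|T|}\prod_{\text{pieces}}h^l\nu^{l_0}(2x)^{v_1}.
\tag{6}
$$

The term vanishes if the group graph is disconnected, because the monomials then split into independent families. Otherwise, let $g$ be the number of vertices of the group graph. Every block met by the tuple either belongs to $T$ or contains a non-signal edge. Hence $g\le1+|T|+\sum l_0$. Since $K\rho^2=1$,

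$$
K^g\rho^{2|T|}\le K\prod_{\text{pieces}}K^{l_0}.
\tag{7}
$$

**Step 3: summing over tuples.** Fix the partition and the choices of summands. Classify tuples by the equalities among their rows, their columns, their row groups and their column groups. There are at most $L^{4L}$ patterns. A pattern determines all the counts above, and whether the partition is retained. It is realized by at most $K^g\prod_{\text{pieces}}k^v$ tuples.

Square (6), and use (7) together with $h\le1/K$ and $v_1\le2l$. The sum of squared terms over one pattern is at most

$$
C^LL^{4L}K\prod_{\text{pieces}}W,\qquad
W:=k^vK^{-2l}(K^5x^3)^{l_0}x^{2v_1}.
$$

Apply Cauchy–Schwarz to the at most $(3L)^L$ expanded terms, and then sum over terms and patterns. This gives

$$
\Sigma_L\le(CL^{10})^LK\max\prod_{\text{pieces}}W ,
\tag{8}
$$

where the maximum is over the configurations in (a) and (b).

**Step 4: the weight of a piece.** Substituting the parameters gives

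$$
\log_zW=528(v-v_1-l_0)+38v_1-48l_1-135l_0 .
\tag{9}
$$

If a connected piece has no signal edge, then $v\le l+1$, and so

$$
\log_zW\le528-135l .
\tag{10}
$$

Otherwise, suppose its signal edges form $s\ge1$ connected components. Then $v_1\le l_1+s$. Contracting these components leaves a connected graph on $v-v_1+s$ vertices, so $v-v_1-l_0\le1-s$. By (9),

$$
\log_zW\le528(1-s)+38s-10l_1-135l_0\le38-10l .
\tag{11}
$$

For $l\ge4$, both (10) and (11) are at most $-l/2$. For a doubled edge, $v=l=2$, and (9) equals $-270$, $-635$ or $-20$ according as $l_1=0$, $1$ or $2$. These values are also at most $-l/2$. In case (a), therefore,

$$
K\prod W\le z^{24-L/2}.
$$

In case (b), (10) and (11) give $W\le z^{258}$, so $KW\le z^{282}=z^{283-L/2}$. Substituting into (8) proves the lemma. $\blacksquare$

### C.4 Proof of Theorem 4.1

We have $z\asymp n^{1/552}$, $R,D\le n^{c_0}$ and $11c_0<1/1104$. For large $n$, it follows that

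$$
16CR(D+1)^{10}z^{-1/2}\le1/2 ,
$$

where $C$ is the constant of Lemma 4.4. That lemma then gives $\sum_{L=2}^{D+1}(16R)^{L-1}\Sigma_L\le z^{283}$.

The prior is supported on $\mathcal S_n$. Lemmas 4.2(5) and 4.3 therefore yield

$$
\sup_{M\in\mathcal S_n}\mathbb E\|\hat M-M\|^2\ge\frac{z^{554}/1024-z^{283}}{n^2}\gtrsim n^{-1+1/276}. \qquad\blacksquare
$$
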